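\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assump}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\pd}{\partial}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\va}{\boldsymbol{a}}
\newcommand{\vb}{\boldsymbol{b}}
\newcommand{\vn}{\boldsymbol{n}}
\newcommand{\vp}{\boldsymbol{p}}
\newcommand{\vt}{\boldsymbol{t}}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\vx}{\boldsymbol{x}}
\newcommand{\vy}{\boldsymbol{y}}
\newcommand{\vz}{\boldsymbol{z}}
\newcommand{\vV}{\boldsymbol{V}}
\newcommand{\vgam}{\boldsymbol{\gamma}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vdiv}{\mathbf{div}}

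\title[A Kouhia--Stenberg Type Method for the Monge--Amp\`ere Equation]
{A Kouhia--Stenberg Type Finite Element Method for Aleksandrov Solutions of the Monge--Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We present a piecewise quadratic finite element method for the planar Monge--Amp\`ere equation. One component of the discrete gradient is nonconforming and the other is conforming, as in the elasticity elements of Kouhia and Stenberg \cite{KS} and of Kwak and Park \cite{KP}. The equation is imposed exactly on each triangle, with no penalty, regularization or wide stencil. We show that the discrete problem is solvable on every admissible mesh. For positive densities its solution is unique and is the limit of a globally convergent iteration. For a uniformly convex $C^2$ domain, $C^2$ boundary data and an arbitrary nonnegative integrable density, we prove uniform convergence to the Aleksandrov solution. The discrete Hessians converge in $L^1$ if the density is locally bounded away from zero and infinity, and at the optimal rate if the solution is smooth and uniformly convex.
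\end{abstract}

\maketitle

\section{Introduction}

We study the Dirichlet problem for the Monge--Amp\`ere equation in a bounded convex domain $\Omega\subset\R^2$: Given a density $f\geq0$ and boundary data $g$, find a convex function $u$ such that
\begin{equation}\label{eq:MA}
\left\{\begin{array}{rl}
\det D^2u=f & \text{in } \Omega,\\
u=g & \text{on } \pd\Omega.
\end{array}\right.
\end{equation}
Here $D^2u$ is the Hessian of $u$. The equation is not uniformly elliptic, and in general it must be understood in the weak sense of Aleksandrov. For instance, the function $u=(|\vx|-\frac12)_+^{3/2}$ on the unit disc has the bounded density $f=9/(8|\vx|)$ for $|\vx|>\frac12$ and $f=0$ otherwise, but it is neither strictly convex nor in $H^2_{\rm loc}$.

The main difficulty in discretizing \eqref{eq:MA} is to obtain convergence to such solutions. Monotone schemes achieve this \cite{OP,Ob,BCM,FJ,NNZ}. However, no fixed stencil is both monotone and consistent for all elliptic operators \cite{MW}, and these schemes use stencils that widen as the mesh is refined or that adapt to the solution. Finite element methods have a fixed local stencil, but their analysis assumes a smooth, uniformly convex solution, and it typically yields a discrete solution only on fine meshes and near the exact one \cite{Bo,BGNS,BSTZ}. We refer to \cite{FGN,NSZ} for surveys.

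Several authors have approached nonsmooth solutions by modifying the problem. Feng and Neilan \cite{FN} added a small fourth-order term, and Awanou \cite{Aw} first smoothed the data. Gallistl and Tran \cite{GT1,GT2} replaced the equation by a uniformly elliptic Bellman equation depending on a small parameter, and proved convergence and a posteriori error bounds. For optimal transport, Lindsey and Rubinstein \cite{LR} relaxed the equation to a convex optimization problem. To our knowledge, the following question has remained open. \emph{Is there a finite element discretization of the equation itself, with a fixed local stencil and no regularization, which is solvable on every mesh and converges to the Aleksandrov solution without any assumption on its regularity?}

Meanwhile, a different stability problem was solved in linear elasticity by treating the two components of a vector field differently. Kouhia and Stenberg \cite{KS} took one component in the linear nonconforming space and the other in the linear conforming space, and Kwak and Park \cite{KP} carried this idea over to virtual elements on polygons. The resulting space is small enough for Korn's inequality and large enough for the inf-sup condition.

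In this paper, we apply this idea to the gradient of $u$ and answer the question affirmatively, for every nonnegative $f\in L^1(\Omega)$, when $\Omega$ is uniformly convex and $\pd\Omega$ and $g$ are of class $C^2$. The mixed choice of components has two consequences. First, the boundary conditions leave exactly one unknown per triangle, so the equation can be imposed on every triangle. Second, the integral of the discrete determinant depends only on boundary values, with no interior jump terms. This identity takes the place of the maximum principle. It gives the solvability of the discrete problem, and it bounds the total Monge--Amp\`ere mass of any limit from above. Since every limit is also a subsolution, it must be the solution. We also prove convergence of the discrete Hessians for nonsmooth solutions, and an optimal error estimate for smooth ones.

Some ingredients are borrowed. The cancellation behind the identity is the orthogonality relation of Arnold and Falk \cite{AF}. Its continuous counterpart underlies the Miranda--Talenti inequality \cite{Gr}, discrete versions of which, with jump terms, were used for uniformly elliptic equations in \cite{SS,NW}. Our iteration is a variant of the Poisson iteration in \cite{BFO}. A subsolution property was combined with mass balance, for optimal transport, in \cite{LR,BD}.

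The paper is arranged as follows. Section 2 contains the model problem and the assumptions on the mesh. In Section 3, we define the method and show that it is solvable. In Section 4, we prove convergence and the error estimate. Section 5 gives our conclusions.

\section{Preliminaries}

For a symmetric matrix $A$, we write $A\geq0$ if it is positive semidefinite. In that case its Frobenius norm satisfies $|A|\leq\tr A$. We set $\va\times\vb=a_1b_2-a_2b_1$. The letter $C$ stands for positive constants independent of the mesh size $h$, and $a\approx b$ means $C^{-1}b\leq a\leq Cb$.

\subsection{Model problem}

\begin{assump}\label{as:data}
The domain $\Omega$ is bounded and convex, and $\pd\Omega$ is of class $C^2$ with curvature $\kappa>0$. Moreover, $g\in C^2(\pd\Omega)$, $f\in L^1(\Omega)$ and $f\geq0$.
\end{assump}

We parametrize $\pd\Omega$ counterclockwise by arc length, as $\vx(s)$, and denote derivatives in $s$ by primes. The unit tangent $\vt$ and the outer normal $\vn=(t_2,-t_1)$ satisfy $\vt'=-\kappa\vn$, $\vn'=\kappa\vt$ and $\vn\times\vt=1$. We fix an extension $G\in C^2(\R^2)$ of $g$.

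Let $u\in C(\ol\Omega)$ be convex. A vector $\vp$ is a \emph{subgradient} of $u$ at $\vx\in\ol\Omega$ if $u(\vy)\geq u(\vx)+\vp\cdot(\vy-\vx)$ for all $\vy\in\ol\Omega$. For a Borel set $E\subset\Omega$, let $\mc Mu(E)$ be the area of the set of all subgradients at points of $E$. Then $\mc Mu$ is a measure, and $u$ is an \emph{Aleksandrov solution} of \eqref{eq:MA} if $\mc Mu=f\dd\vx$ and $u=g$ on $\pd\Omega$. Under Assumption \ref{as:data} there is exactly one such solution \cite[Theorem 1.6.2]{Gu}.

The distributional Hessian of a convex function $u$ is a measure. If $A$ is the density of its absolutely continuous part, then
\begin{equation}\label{eq:ac}
\mc Mu\geq(\det A)\dd\vx .
\end{equation}
Indeed, the Hessians of the mollifications of $u$ tend to $A$ almost everywhere, and their Monge--Amp\`ere measures tend weakly to $\mc Mu$ \cite[Section 1.2]{Gu}. Thus \eqref{eq:ac} follows from Fatou's lemma.

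\subsection{Mesh regularity}

Let $\vz_L$ and $\vz_R$ be the leftmost and rightmost points of $\pd\Omega$. Let $\{\mc T_h\}_h$ be a sequence of conforming triangulations of convex polygons $\Omega_h$, with maximal diameter $h\to0$.

\begin{assump}\label{as:mesh}
There is $\rho>0$ such that, for every $h$,
\begin{enumerate}[label=(\roman*)]
\item every boundary vertex of $\mc T_h$ lies on $\pd\Omega$;
\item $\vz_L$ and $\vz_R$ are vertices of $\mc T_h$;
\item every angle of every triangle is at least $\rho$.
\end{enumerate}
\end{assump}

Both assumptions are in force from now on. We write $h_K$ for the diameter of a triangle $K$ and $\vx_e$ for the midpoint of an edge $e$. Let $\mc E_h^b$ and $\mc V_h^b$ be the sets of boundary edges and boundary vertices, and let $\mc V_h^*=\mc V_h^b\setminus\{\vz_L,\vz_R\}$.

An edge $e\in\mc E_h^b$ runs counterclockwise from $\va$ to $\vb$ and cuts off an arc $\hat e$ of $\pd\Omega$. Let $\vt_e$ and $\vn_e$ be its unit tangent and outer normal. By (ii), $\hat e$ lies in the upper or the lower part of $\pd\Omega$, so $t_{e,1}\neq0$. We set
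\[
\sigma_e=\frac{t_{e,2}}{t_{e,1}},\qquad g_e=\frac{g(\vb)-g(\va)}{|e|}.
\]
At a vertex $\vz\in\mc V_h^b$, the subscripts $-$ and $+$ refer to the incoming edge $e_-$ and the outgoing edge $e_+$. Let $\ell_z=\frac12(|e_-|+|e_+|)$, and let $\theta_z\in(0,\pi)$ be the angle from $\vt_-$ to $\vt_+$. We define
\begin{equation}\label{eq:kz}
k_z=\sigma_+-\sigma_-=\frac{\sin\theta_z}{t_{-,1}\,t_{+,1}} .
\end{equation}
For $\vz\in\mc V_h^*$ the numbers $t_{\pm,1}$ have the same sign, and hence $k_z>0$.

\begin{lemma}\label{lem:geo}
As $h\to0$, uniformly in $\vz\in\mc V_h^b$, we have $|e_\pm|\approx\ell_z$ and
\begin{gather*}
\vt_\pm=\vt(\vz)+O(\ell_z),\qquad g_\pm=g'(\vz)+O(\ell_z),\\
\sin\theta_z=\ell_z\big(\kappa(\vz)+o(1)\big),\qquad g_+-g_-=\ell_z\big(g''(\vz)+o(1)\big),\\
|t_{\pm,1}|\approx\ell_z+\dist(\vz,\{\vz_L,\vz_R\}).
\end{gather*}
\end{lemma}

\begin{proof}
By (iii), edges with a common vertex have comparable lengths. Since $|\hat e|=|e|(1+O(|e|^2))$, Taylor's formula gives
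\[
g_\pm=g'(\vz)\pm\tfrac12|e_\pm|g''(\vz)+o(\ell_z),\qquad
\vt_\pm=\vt(\vz)\mp\tfrac12|e_\pm|\kappa(\vz)\vn(\vz)+o(\ell_z).
\]
This proves the first two lines, because $\sin\theta_z=\vt_-\times\vt_+$. For the last line, note that $t_{e,1}=|e|^{-1}\int_{\hat e}t_1\dd s$ and that $t_1$ does not change sign on $\hat e$. Moreover, $|t_1|\approx\dist(\cdot,\{\vz_L,\vz_R\})$ on $\pd\Omega$, since $\kappa$ is continuous and positive.
\end{proof}

\section{Kouhia--Stenberg Type Method}

\subsection{Kouhia--Stenberg type finite element space}

Let $V_{h,nc}$ be the space of piecewise affine functions on $\mc T_h$ that are continuous at the midpoints of the interior edges, and let $V_{h,c}$ be its subspace of continuous functions. The Kouhia--Stenberg space is
\[
\vV_h=V_{h,nc}\times V_{h,c}.
\]
We denote elementwise derivatives by $\nabla_h$, $D_h^2$ and $\Delta_h$, and we define
\[
W_h=\left\{w:\ w|_K\in\mathbb P_2(K)\ \ \forall K\in\mc T_h,\ \ w\text{ is continuous at the vertices},\ \ \nabla_hw\in\vV_h\right\}.
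\]
Thus $W_h$ consists of the Morley functions for which $\pd_2w$ is continuous. On every edge $e$ with endpoints $\va$ and $\vb$, a function $w\in W_h$ satisfies
\begin{equation}\label{eq:edge}
w(\vb)-w(\va)=\nabla w(\vx_e)\cdot(\vb-\va).
\end{equation}
If no edge is vertical, \eqref{eq:edge} determines $\pd_1w(\vx_e)$ from the vertex values of $w$ and $\pd_2w$, which then serve as degrees of freedom. Vertical interior edges are also allowed, and no condition on the directions of the edges is used below.

The boundary conditions are built into the affine space
\[
W_h^g=\left\{w\in W_h:\ w=g\text{ on }\mc V_h^b,\ \ \pd_2w=\pd_2G\text{ at }\vz_L\text{ and }\vz_R\right\}.
\]
At $\vz_L$ and $\vz_R$ the derivative $\pd_2$ is tangential, so $W_h^g$ does not depend on the extension $G$. We write $W_h^0$ for the corresponding space with zero data.

\subsection{Discrete problem}

Let $Q_h$ be the space of piecewise constants, and let $f_h\in Q_h$ consist of the mean values of $f$. Then $\|f-f_h\|_{L^1(\Omega_h)}\to0$. The discretization of \eqref{eq:MA} reads: Find $u_h\in W_h^g$ such that
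\begin{equation}\label{eq:disc}
\det D_h^2u_h=f_h\quad\text{and}\quad D_h^2u_h\geq0\qquad\text{on every }K\in\mc T_h.
\end{equation}
Each equation involves only the unknowns of one triangle.

\subsection{Preliminary results}

The whole analysis rests on the following identity.

\begin{lemma}\label{lem:det}
Let $\vv=(v_1,v_2)\in\vV_h$, and put $\alpha_e=\vv(\vx_e)\cdot\vt_e/t_{e,1}$ for $e\in\mc E_h^b$. Then
\begin{equation}\label{eq:det}
\int_{\Omega_h}\det\nabla_h\vv\dd\vx=\sum_{\vz\in\mc V_h^b}\Big(\tfrac12k_zv_2(\vz)^2-(\alpha_+-\alpha_-)v_2(\vz)\Big).
\end{equation}
\end{lemma}

\begin{proof}
By Green's formula, $\int_K\det\nabla\vv\dd\vx=\oint_{\pd K}v_1\dd v_2$. An edge of $K$ running from $\va$ to $\vb$ contributes $v_1(\vx_e)(v_2(\vb)-v_2(\va))$. Since $v_1$ is continuous at midpoints and $v_2$ is continuous at vertices, the interior edges cancel. On a boundary edge we have $v_1(\vx_e)=\alpha_e-\frac12\sigma_e(v_2(\va)+v_2(\vb))$, so its contribution is
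\[
\alpha_e\big(v_2(\vb)-v_2(\va)\big)-\tfrac12\sigma_e\big(v_2(\vb)^2-v_2(\va)^2\big).
\]
Collecting the terms at each vertex gives \eqref{eq:det}.
\end{proof}

For $w\in W_h^0$ and $\vv=\nabla_hw$, we have $\alpha_e=0$ by \eqref{eq:edge}. Therefore
\begin{equation}\label{eq:MT}
\int_{\Omega_h}\det D_h^2w\dd\vx=\frac12\sum_{\vz\in\mc V_h^*}k_z\,\pd_2w(\vz)^2\geq0\qquad\forall w\in W_h^0 .
\end{equation}

For general data, define $\vp_z\in\R^2$ by $\vp_z\cdot\vt_\pm=g_\pm$. For $w\in W_h^g$, we set
\[
d_z=\pd_2w(\vz)-p_{z,2}\quad(\vz\in\mc V_h^b),\qquad \psi_e=\nabla w(\vx_e)\cdot\vn_e\quad(e\in\mc E_h^b).
\]
By \eqref{eq:edge}, $\nabla w(\vx_e)\cdot\vt_e=g_e$. Hence $\alpha_\pm=p_{z,1}+\sigma_\pm p_{z,2}$, so that $\alpha_+-\alpha_-=k_zp_{z,2}$. Completing the square in \eqref{eq:det}, we obtain
\begin{equation}\label{eq:mass}
\int_{\Omega_h}\det D_h^2w\dd\vx=\frac12\sum_{\vz\in\mc V_h^*}k_zd_z^2+c_h,
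\qquad
c_h=\frac12\sum_{\vz\in\{\vz_L,\vz_R\}}k_zd_z^2-\frac12\sum_{\vz\in\mc V_h^b}k_zp_{z,2}^2 .
\end{equation}
The number $c_h$ does not depend on $w\in W_h^g$.

If $e\in\mc E_h^b$ has endpoints $\va$ and $\vb$, the vector $\nabla w(\vx_e)-\frac12(\vp_a+\vp_b)$ is orthogonal to $\vt_e$, and its second component is $\frac12(d_a+d_b)$. Since $n_{e,2}=-t_{e,1}$, it follows that
\begin{equation}\label{eq:psi}
\psi_e=\chi_e+\tfrac12(\vp_a+\vp_b)\cdot\vn_e,\qquad\text{where}\quad\chi_e=-\frac{d_a+d_b}{2t_{e,1}} .
\end{equation}
Finally, the divergence theorem on each triangle gives
\begin{equation}\label{eq:lap}
\int_{\Omega_h}\Delta_hw\dd\vx=\sum_{e\in\mc E_h^b}|e|\,\psi_e .
\end{equation}

\begin{lemma}\label{lem:poisson}
For each $q\in Q_h$ there is exactly one $S_hq\in W_h^g$ with $\Delta_hS_hq=q$.
\end{lemma}

\begin{proof}
Let $N_V$, $N_E$, $N_T$ and $N_B$ be the numbers of vertices, edges, triangles and boundary vertices. Euler's formula and $3N_T=2N_E-N_B$ give $N_T+N_B+2=2N_V$.

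Consider the pairs $(U,\vv)$, with $U$ a function on the vertices and $\vv\in\vV_h$, such that $U(\vb)-U(\va)=\vv(\vx_e)\cdot(\vb-\va)$ on every edge. These are $N_E$ linear conditions on $2N_V+N_E$ unknowns. They imply that $\vv$ has zero circulation around each triangle $K$. Hence $\vv|_K$ is the gradient of a unique quadratic that agrees with $U$ at the vertices of $K$. Thus these pairs correspond bijectively to the elements of $W_h$, and $\dim W_h\geq2N_V$.

It now suffices to show that the linear map
\[
w\mapsto\big(\Delta_hw,\ w|_{\mc V_h^b},\ \pd_2w(\vz_L),\ \pd_2w(\vz_R)\big)
\]
from $W_h$ to $\R^{2N_V}$ is injective. If $w\in W_h^0$ and $\Delta_hw=0$, then $\det D_h^2w=-\frac12|D_h^2w|^2$, and \eqref{eq:MT} gives $D_h^2w=0$. Then $w$ is affine on $\Omega_h$. It vanishes at three non-collinear points, so $w=0$.
\end{proof}

\subsection{Existence and uniqueness}

For symmetric matrices, we use the seminorm
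\[
\delta(A)=\big((A_{11}-A_{22})^2+4A_{12}^2\big)^{1/2},\qquad\text{which satisfies}\quad\delta(A)^2=(\tr A)^2-4\det A.
\]
We define $F_h:Q_h\to Q_h$ by
\[
F_h(q)=\big(\delta(D_h^2S_hq)^2+4f_h\big)^{1/2}=\big(q^2-4\det D_h^2S_hq+4f_h\big)^{1/2}.
\]
Then $q=F_h(q)$ if and only if $q\geq0$ and $\det D_h^2S_hq=f_h$. This is the case if and only if $S_hq$ solves \eqref{eq:disc}.

\begin{theorem}\label{thm:exist}
The problem \eqref{eq:disc} has a solution for every $h$. If $f_h>0$ on every triangle, the solution $u_h$ is unique, and for any $q^0\in Q_h$ the iteration $q^{j+1}=F_h(q^j)$ converges linearly to $\Delta_hu_h$.
\end{theorem}

\begin{proof}
Suppose that $q=\vartheta F_h(q)$ with $0\leq\vartheta\leq1$, and let $w=S_hq$. Then $0\leq q\leq F_h(q)$, which gives $\det D_h^2w\leq f_h$. By \eqref{eq:mass} and $k_z>0$, the numbers $d_z$ are bounded independently of $q$ and $\vartheta$. By \eqref{eq:psi} and \eqref{eq:lap}, so is $\|q\|_{L^1(\Omega_h)}=\int_{\Omega_h}\Delta_hw\dd\vx$. Since $F_h$ is continuous and $Q_h$ is finite-dimensional, Schaefer's theorem provides a fixed point $q^*$.

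For $q,\tilde q\in Q_h$, the function $w=S_hq-S_h\tilde q$ lies in $W_h^0$. By \eqref{eq:MT},
\[
\|\delta(D_h^2w)\|_{L^2(\Omega_h)}^2=\|q-\tilde q\|_{L^2(\Omega_h)}^2-4\int_{\Omega_h}\det D_h^2w\dd\vx\leq\|q-\tilde q\|_{L^2(\Omega_h)}^2 .
\]
On any closed $L^2$-ball centred at $q^*$, the values $\delta(D_h^2S_hq)$ are bounded by some $L$. If $f_h>0$, the function $y\mapsto(y^2+4f_h)^{1/2}$ has Lipschitz constant at most $L(L^2+4\min f_h)^{-1/2}<1$ on $[0,L]$. Hence $F_h$ is a strict contraction of every such ball, and the remaining assertions follow.
\end{proof}

The contraction factor may depend on $h$ and on $q^0$. When $f_h$ vanishes somewhere we do not claim uniqueness, and $u_h$ denotes any solution of \eqref{eq:disc}.

\section{Convergence of the Method}

\subsection{Preliminary results}

For $\psi\in L^2(\pd\Omega)$, we define
\[
J(\psi)=\int_{\pd\Omega}\Big(\tfrac12\kappa\psi^2+g''\psi+\tfrac12\kappa(g')^2\Big)\dd s .
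\]
For smooth $\psi$, this is the signed area enclosed by the curve $g'\vt+\psi\vn$. The next two lemmas compare $J$ with the discrete mass and with the Monge--Amp\`ere mass. Let $\psi_h$ and $\chi_h$ be the functions on $\pd\Omega$ that equal $\psi_e$ and $\chi_e$ on each arc $\hat e$, computed from $w=u_h$.

\begin{lemma}\label{lem:bdry}
For small $h$, the functions $\psi_h$ are bounded in $L^2(\pd\Omega)$. Every weak limit $\psi$ of a subsequence satisfies $J(\psi)\leq\int_\Omega f\dd\vx$.
\end{lemma}

\begin{proof}
We first find the limit of $c_h$. Let $\tau_\pm=\vp_z\cdot\vn_\pm$. From $\vt_+=\vt_-\cos\theta_z-\vn_-\sin\theta_z$ and $\vn_+=\vn_-\cos\theta_z+\vt_-\sin\theta_z$, we get
\[
\tau_-=\frac{g_-\cos\theta_z-g_+}{\sin\theta_z},\qquad\tau_+=\frac{g_--g_+\cos\theta_z}{\sin\theta_z}.
\]
By Lemma \ref{lem:geo}, $\tau_\pm=-g''(\vz)/\kappa(\vz)+o(1)$. In particular, the vectors $\vp_z$ are bounded, and \eqref{eq:psi} shows that
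\begin{equation}\label{eq:shift}
\chi_h-\psi_h\to g''/\kappa\quad\text{uniformly on }\pd\Omega .
\end{equation}
Expanding $\vp_z=g_\pm\vt_\pm+\tau_\pm\vn_\pm$, we find $\sigma_\pm p_{z,2}^2=\sigma_\pm g_\pm^2-g_\pm\tau_\pm-p_{z,1}p_{z,2}$. We subtract these two identities and sum over $\vz$. The terms $\sigma_\pm g_\pm^2$ telescope, and we obtain
\[
-\sum_{\vz\in\mc V_h^b}k_zp_{z,2}^2=\sum_{\vz\in\mc V_h^b}(g_+\tau_+-g_-\tau_-)
=\sum_{\vz\in\mc V_h^b}\frac{(g_+^2+g_-^2)(1-\cos\theta_z)-(g_+-g_-)^2}{\sin\theta_z}.
\]
By Lemma \ref{lem:geo}, each term of the last sum equals $\ell_z\big(\kappa(g')^2-(g'')^2/\kappa+o(1)\big)$, evaluated at $\vz$.

At $\vz\in\{\vz_L,\vz_R\}$, the tangent $\vt(\vz)$ is vertical, so
\[
|d_z|=|g'(\vz)-\vp_z\cdot\vt(\vz)|\leq|g'(\vz)-g_+|+|\vp_z|\,|\vt_+-\vt(\vz)|\leq C\ell_z .
\]
Also $|k_z|\leq C/\ell_z$ by \eqref{eq:kz} and Lemma \ref{lem:geo}. Thus $|k_z|d_z^2\leq Ch$ at these two vertices, and
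\[
c_h\to c:=\frac12\int_{\pd\Omega}\Big(\kappa(g')^2-\frac{(g'')^2}{\kappa}\Big)\dd s .
\]
By \eqref{eq:mass} and \eqref{eq:disc},
\begin{equation}\label{eq:sum}
\frac12\sum_{\vz\in\mc V_h^*}k_zd_z^2\leq\int_\Omega f\dd\vx-c+o(1).
\end{equation}

Next, \eqref{eq:psi} gives $|e|\chi_e^2\leq|e|(d_a^2+d_b^2)/(2t_{e,1}^2)$. After summation over $e$, the coefficient of $d_z^2$ is
\[
\omega_z=\frac{|e_-|}{2t_{-,1}^2}+\frac{|e_+|}{2t_{+,1}^2}.
\]
By \eqref{eq:kz} and Lemma \ref{lem:geo}, $\omega_z\leq C|k_z|$ for all $\vz\in\mc V_h^b$. Hence $\chi_h$ and $\psi_h$ are bounded in $L^2(\pd\Omega)$. Moreover, $\kappa(\vz)\omega_z/k_z\to1$ uniformly on compact subsets of $\pd\Omega\setminus\{\vz_L,\vz_R\}$. For such a compact set $E$, it follows that
\[
\int_E\kappa\chi_h^2\dd s\leq(1+o(1))\sum_{\vz\in\mc V_h^*}k_zd_z^2 .
\]
We use \eqref{eq:shift}, \eqref{eq:sum} and weak lower semicontinuity, and then let $E$ exhaust $\pd\Omega\setminus\{\vz_L,\vz_R\}$. This yields
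\[
J(\psi)=\frac12\int_{\pd\Omega}\kappa\Big(\psi+\frac{g''}{\kappa}\Big)^2\dd s+c\leq\int_\Omega f\dd\vx.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:image}
Let $u\in C(\ol\Omega)$ be convex with $u=g$ on $\pd\Omega$. Let $\psi_0$ be a measurable function such that $g'\vt+\psi_0\vn$ is a subgradient of $u$ at almost every point of $\pd\Omega$. If $\psi\in L^2(\pd\Omega)$ and $\psi\geq\psi_0$ almost everywhere, then
\[
\mc Mu(\Omega)+\frac12\int_{\pd\Omega}\kappa(\psi-\psi_0)^2\dd s\leq J(\psi).
\]
\end{lemma}

\begin{proof}
The map $\Lambda(s,\tau)=g'(s)\vt(s)+\tau\vn(s)$ is of class $C^1$, and its Jacobian is $\pd_\tau\Lambda\times\pd_s\Lambda=g''+\kappa\tau$. For $\vp\in\R^2$, let $\phi_p(s)=\vp\cdot\vx(s)-g(s)$. If $s$ maximizes $\phi_p$, then $\vp=\Lambda(s,\tau)$ for some $\tau$, and $\phi_p''(s)\leq0$ means $g''(s)+\kappa(s)\tau\geq0$. Conversely, $s$ maximizes $\phi_p$ for $\vp=\Lambda(s,\tau)$ if and only if
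\[
\tau\geq\tau_0(s):=\sup_{r\neq s}\frac{g(s)-g(r)+g'(s)\vt(s)\cdot(\vx(r)-\vx(s))}{\vn(s)\cdot(\vx(s)-\vx(r))},
\]
and it is the only maximizer if $\tau>\tau_0(s)$. The numerator is $O(|\vx(r)-\vx(s)|^2)$, and the denominator is comparable to $|\vx(r)-\vx(s)|^2$. So $\tau_0$ is bounded, and it is lower semicontinuous. Consequently, $\Lambda$ maps $\Sigma=\{\tau\geq\tau_0(s)\}$ onto $\R^2$, its Jacobian is nonnegative on $\Sigma$, and a point with $\tau>\tau_0(s)$ shares its image with no other point of $\Sigma$.

We claim that $J(\tau_0)=0$. Fix a constant $R>\sup\tau_0$. Then $\Gamma=\Lambda(\cdot,R)$ is a $C^1$ Jordan curve. The set $X=\Lambda(\{\tau>R\})$ is open, connected, unbounded and disjoint from $\Gamma$. Since $|\Lambda(s,\tau)|\geq|\tau|$, the set $X\cup\Gamma$ is closed. Hence $X$ is the exterior of $\Gamma$, and the area of its complement is
\[
\frac12\left|\int_{\pd\Omega}\Lambda\times\pd_s\Lambda\dd s\right|=\frac12\int_{\pd\Omega}\kappa\big(R^2+(g')^2\big)\dd s=J(R),
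\]
where we used $\int_{\pd\Omega}g''\dd s=0$. This complement is $\Lambda(\{\tau_0\leq\tau\leq R\})$. By the area formula, its area also equals
\[
\int_{\pd\Omega}\int_{\tau_0}^R(g''+\kappa\tau)\dd\tau\dd s=J(R)-J(\tau_0).
\]
This proves the claim.

Let $N$ be the null set of those $s$ for which $\Lambda(s,\psi_0(s))$ is not a subgradient of $u$ at $\vx(s)$. For $s\notin N$, the subgradient inequality restricted to $\pd\Omega$ gives $\psi_0(s)\geq\tau_0(s)$. Now let $\vp$ be a subgradient at a point $\vy\in\Omega$, and write $\vp=\Lambda(s,\tau)$ with $(s,\tau)\in\Sigma$. If $s\notin N$, the monotonicity of subgradients gives
\[
0\leq\big(\Lambda(s,\psi_0(s))-\vp\big)\cdot(\vx(s)-\vy)=(\psi_0(s)-\tau)\,\vn(s)\cdot(\vx(s)-\vy),
\]
and so $\tau\leq\psi_0(s)$. Since $\Lambda(N\times\R)$ is a null set, the area formula yields
\[
\mc Mu(\Omega)\leq\int_{\pd\Omega}\int_{\tau_0}^{\psi_0}(g''+\kappa\tau)\dd\tau\dd s
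=J(\psi)-\int_{\pd\Omega}\int_{\psi_0}^{\psi}(g''+\kappa\tau)\dd\tau\dd s .
\]
Finally, $g''+\kappa\tau\geq\kappa(\tau-\psi_0)$ for $\tau\geq\psi_0$, because $g''+\kappa\psi_0\geq0$. The lemma follows.
\end{proof}

We next prove a compactness result. We write $A_h=D_h^2u_h$, extended by zero outside $\Omega_h$, and $|v|_{1,h}=\|\nabla_hv\|_{L^2(\Omega_h)}$. We use three facts on functions of bounded variation \cite[Theorems 3.23 and 3.87, Lemma 3.76]{AFP}. Bounded subsets of $BV$ with a common compact support are precompact in $L^1$. A $BV$ function on a Lipschitz domain has a trace, which is attained in the mean at almost every boundary point and satisfies Green's formula. In the plane, the derivative of a $BV$ function has no atoms.

\begin{lemma}\label{lem:compact}
Every subsequence of $\{u_h\}$ has a further subsequence along which $\psi_h\rightharpoonup\psi$ in $L^2(\pd\Omega)$, $A_h\dd\vx$ converges weakly-$*$ on $\ol\Omega$ to a matrix-valued measure $\mc A\geq0$, and
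\[
\|u-u_h\|_{L^\infty(\Omega_h)}+|u-u_h|_{1,h}\to0
\]
for a convex function $u\in C(\ol\Omega)$ with $u=g$ on $\pd\Omega$. Moreover, there is a measurable function $\psi_0\leq\psi$ such that $g'\vt+\psi_0\vn$ is a subgradient of $u$ at almost every point of $\pd\Omega$, and
\begin{equation}\label{eq:A}
\mc A=D^2u\quad\text{in }\Omega,\qquad\mc A=(\psi-\psi_0)\,\vn\otimes\vn\dd s\quad\text{on }\pd\Omega .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: bounds.} Let $\nu_h$ be the sum of the measures $(1+\tr A_h)\dd\vx$ on $\Omega_h$ and $(1+|\psi_h|)\dd s$ on $\pd\Omega$. By \eqref{eq:lap} and Lemma \ref{lem:bdry}, its total mass is bounded. Since $|A_h|\leq\tr A_h$, we may assume that $\psi_h$, $|\psi_h|$ and $A_h\dd\vx$ converge weakly.

Let $Z_h\in V_{h,c}$ agree with $u_h-G$ at the vertices. It vanishes on $\pd\Omega_h$, and we extend it by zero. On each triangle, the standard interpolation estimate gives
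\begin{equation}\label{eq:interp}
\|u_h-G-Z_h\|_{L^\infty(K)}+h_K\|\nabla(u_h-G-Z_h)\|_{L^\infty(K)}\leq C\nu_h(K).
\end{equation}
The measure $D^2Z_h$ consists of the jumps of $\nabla Z_h$, which are constant on each edge, and we evaluate them at the midpoints. There $\nabla_h(u_h-G)$ is continuous for an interior edge, and is bounded by $C(1+|\psi_e|)$ for a boundary edge. Hence \eqref{eq:interp} implies that, for all balls,
\begin{equation}\label{eq:local}
|D^2Z_h|(B_r(\vx))\leq C\nu_h(B_{r+2h}(\vx)).
\end{equation}
Thus $\nabla Z_h$ is bounded in $BV(\R^2)$. Along a subsequence, $Z_h\to Z$ in $W^{1,1}(\R^2)$ with $\nabla Z\in BV(\R^2)$. We set $u=G+Z$. By \eqref{eq:interp}, $\|\nabla u-\nabla_hu_h\|_{L^1(\Omega_h)}\to0$.

\emph{Step 2: the limit measure.} Let $\Psi\in C^1(\ol\Omega)^{2\times2}$ and $\vv=\nabla_hu_h$. On each triangle,
\[
\int_K(A_h:\Psi+\vv\cdot\vdiv\Psi)\dd\vx=\int_{\pd K}\vv\cdot\Psi\vn_K\dd s .
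\]
On an edge $e$ of $K$, the function $\vv-\vv(\vx_e)$ has mean zero. So replacing $\vv$ by $\vv(\vx_e)$ on each edge changes the right-hand side by at most $Ch_K\nu_h(K)$. After this replacement the interior edges cancel, and on the boundary edges $\vv(\vx_e)=g_e\vt_e+\psi_e\vn_e$. Letting $h\to0$, we obtain
\[
\int_{\ol\Omega}\Psi:\mathrm d\mc A+\int_\Omega\nabla u\cdot\vdiv\Psi\dd\vx=\int_{\pd\Omega}(g'\vt+\psi\vn)\cdot\Psi\vn\dd s .
\]
Let $\vgam$ be the trace of $\nabla u|_\Omega$. Comparison with Green's formula shows that $\mc A=D^2u$ in $\Omega$ and $\mc A=(g'\vt+\psi\vn-\vgam)\otimes\vn\dd s$ on $\pd\Omega$. Since $\mc A$ is symmetric and positive semidefinite, we have $\vgam=g'\vt+\psi_0\vn$ with $\psi_0\leq\psi$. This proves \eqref{eq:A}.

\emph{Step 3: strong convergence.} By \eqref{eq:A}, $\mc A$ has no atoms, and hence neither does the weak limit of $\nu_h$. Given $\varepsilon>0$, we can therefore choose $r>0$ such that $\nu_h(B_{3r}(\vx))\leq\varepsilon$ for all $\vx$ and all small $h$.

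A compactly supported continuous function $Y$ with $\nabla Y\in BV(\R^2)$ satisfies
\[
\|Y\|_{L^\infty}+\|\nabla Y\|_{L^2}\leq C|D^2Y|(\R^2).
\]
For smooth $Y$ this follows by integrating $\pd_1\pd_2Y$ and by the Sobolev inequality, and the general case follows by mollification. We apply it to $Y=\zeta(Z_h-Z_{h'})$, where the cutoff function $\zeta$ equals one on $B_r=B_r(\vx)$ and is supported in $B_{2r}$. By \eqref{eq:local}, for small $h$ and $h'$,
\[
\|Z_h-Z_{h'}\|_{L^\infty(B_r)}+\|\nabla(Z_h-Z_{h'})\|_{L^2(B_r)}\leq C(\nu_h+\nu_{h'})(B_{3r})+C_r\|Z_h-Z_{h'}\|_{W^{1,1}} .
\]
Cover $\ol\Omega$ by finitely many balls $B_r$ whose triples have bounded overlap. The terms $(\nu_h+\nu_{h'})(B_{3r})$ are at most $2\varepsilon$, and the sum of their squares is at most $C\varepsilon$. Hence $Z_h$ is a Cauchy sequence in $L^\infty$ and in $H^1$. Since $\max_K\nu_h(K)\to0$ and $\sum_K\nu_h(K)^2\to0$, the stated convergence follows from \eqref{eq:interp}. The limit $u$ is continuous and equals $g$ on $\pd\Omega$. It is convex because $D^2u\geq0$.

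\emph{Step 4: subgradients.} The trace is attained in the mean at almost every $\vx\in\pd\Omega$. For such $\vx$, there are points $\vy_j\to\vx$ in $\Omega$ at which $u$ is differentiable and $\nabla u(\vy_j)\to\vgam(\vx)$. Passing to the limit in the subgradient inequality at $\vy_j$, we see that $\vgam(\vx)$ is a subgradient at $\vx$.
\end{proof}

\subsection{Convergence to the Aleksandrov solution}

We can now prove the main theorem.

\begin{theorem}\label{thm:conv}
Suppose that Assumptions \ref{as:data} and \ref{as:mesh} hold. Let $u$ be the Aleksandrov solution of \eqref{eq:MA}, and let $u_h$ be any solution of \eqref{eq:disc}. Then
\[
\|u-u_h\|_{L^\infty(\Omega_h)}+|u-u_h|_{1,h}\to0\qquad\text{as }h\to0 .
\]
\end{theorem}

\begin{proof}
Consider a subsequence as in Lemma \ref{lem:compact}, and for the moment let $u$ denote its limit. Let $A$ be the density of the absolutely continuous part of $D^2u$. For every $2\times2$ matrix $H\geq0$,
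\[
2\sqrt{\det H}=\inf\{B:H\ \mid\ B\geq0,\ \det B=1\}.
\]
For each such constant matrix $B$, we thus have $B:A_h\geq2\sqrt{f_h}$ on $\Omega_h$. Since $\|\sqrt{f_h}-\sqrt f\|_{L^2(\Omega_h)}\to0$, we get $B:\mc A\geq2\sqrt f\dd\vx$, and hence $B:A\geq2\sqrt f$ almost everywhere. Taking the infimum over a countable dense set of matrices $B$ gives $\det A\geq f$. By \eqref{eq:ac},
\begin{equation}\label{eq:sub}
\mc Mu\geq(\det A)\dd\vx\geq f\dd\vx .
\end{equation}
On the other hand, Lemmas \ref{lem:image} and \ref{lem:bdry} give
\begin{equation}\label{eq:super}
\mc Mu(\Omega)+\frac12\int_{\pd\Omega}\kappa(\psi-\psi_0)^2\dd s\leq J(\psi)\leq\int_\Omega f\dd\vx .
\end{equation}
Together, \eqref{eq:sub} and \eqref{eq:super} force
\begin{equation}\label{eq:equal}
\mc Mu=f\dd\vx,\qquad\det A=f\ \text{ a.e.},\qquad\psi=\psi_0 .
\end{equation}
Thus $u$ is the Aleksandrov solution. Since that solution is unique, the whole sequence converges.
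\end{proof}

The equalities \eqref{eq:equal} also give convergence of second derivatives.

\begin{theorem}\label{thm:hess}
In the setting of Theorem \ref{thm:conv}, let $A$ be the density of the absolutely continuous part of $D^2u$. Then $D_h^2u_h\to A$ in measure on the set $\{f>0\}$. If $f>0$ almost everywhere and $u\in W^{2,1}_{\rm loc}(\Omega)$, then
\[
\|D^2u-D_h^2u_h\|_{L^1(\Omega_h)}\to0 .
\]
In particular, this holds whenever $f$ and $1/f$ are locally bounded in $\Omega$.
\end{theorem}

\begin{proof}
By \eqref{eq:A} and \eqref{eq:equal}, the whole sequence $A_h\dd\vx$ converges weakly-$*$ on $\ol\Omega$ to $D^2u$, with no mass on $\pd\Omega$. By Lusin's theorem, the set $\{f>0\}$ is exhausted, up to a null set, by compact sets $E\subset\Omega$ on which $A$ is continuous, $\det A=f$, and the singular part of $D^2u$ vanishes. Fix such a set $E$, and extend $fA^{-1}|_E$ to a continuous positive semidefinite field on $\ol\Omega$. Weak convergence of nonnegative measures is upper semicontinuous on compact sets, so
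\[
\limsup_{h\to0}\int_EfA^{-1}:A_h\dd\vx\leq\int_EfA^{-1}:A\dd\vx=2\int_Ef\dd\vx .
\]
Let $\lambda_1,\lambda_2$ be the eigenvalues of $A^{-1/2}A_hA^{-1/2}$. For small $h$, we have $\lambda_1+\lambda_2=A^{-1}:A_h$ and $\lambda_1\lambda_2=f_h/f$ on $E$. Therefore
\[
\int_Ef\big(\sqrt{\lambda_1}-\sqrt{\lambda_2}\big)^2\dd\vx=\int_E\big(fA^{-1}:A_h-2\sqrt{ff_h}\big)\dd\vx\to0 .
\]
Since $\lambda_1\lambda_2\to1$ in measure on $E$, both eigenvalues tend to $1$ in measure. This proves the first assertion.

Under the additional hypotheses, $A_h\to A$ in measure on $\Omega$ and $\int_\Omega\tr A_h\dd\vx\to\int_\Omega\tr A\dd\vx<\infty$. By Scheff\'e's lemma, $\tr A_h\to\tr A$ in $L^1(\Omega)$. Since $|A_h|\leq\tr A_h$, it follows that $A_h\to A$ in $L^1(\Omega)$.

Finally, suppose that $f$ and $1/f$ are locally bounded. Then planar Aleksandrov solutions are strictly convex \cite[Theorem 2.19]{Fi}, and strictly convex solutions with such a density belong to $W^{2,1}_{\rm loc}$ \cite{DF}.
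\end{proof}

\subsection{Error analysis}

For smooth solutions, Lemma \ref{lem:det} gives the optimal rate. It is not necessary to know beforehand that $u_h$ is close to $u$.

\begin{theorem}\label{thm:rate}
Suppose, in addition, that $u\in C^3(\ol\Omega)$ and that $f\geq f_0$ for a constant $f_0>0$. Then, for small $h$,
\[
\|D^2u-D_h^2u_h\|_{L^1(\Omega_h)}\leq Ch .
\]
If the meshes are quasi-uniform, then also $\|D^2u-D_h^2u_h\|_{L^2(\Omega_h)}\leq Ch$.
\end{theorem}

\begin{proof}
Let $A=D^2u$, and let $\vxi\in V_{h,c}\times V_{h,c}\subset\vV_h$ be the nodal interpolant of $\nabla u$, so that $|A-\nabla\vxi|\leq Ch$. We apply Lemma \ref{lem:det} to $\vv=\nabla_hu_h-\vxi$. Here $v_2(\vz_L)=v_2(\vz_R)=0$. By \eqref{eq:edge}, $\vv(\vx_e)\cdot\vt_e$ is the error of the trapezoidal rule for the mean of $\nabla u\cdot\vt_e$ over $e$. Hence $|\alpha_e|\leq C|e|^2/|t_{e,1}|$. Minimizing each term of \eqref{eq:det} over $v_2(\vz)$ and using \eqref{eq:kz} and Lemma \ref{lem:geo}, we obtain
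\begin{equation}\label{eq:lower}
\int_{\Omega_h}\det\nabla_h\vv\dd\vx\geq-\sum_{\vz\in\mc V_h^*}\frac{(\alpha_+-\alpha_-)^2}{2k_z}\geq-C\sum_{\vz\in\mc V_h^*}\ell_z^3\geq-Ch^2 .
\end{equation}

Let $\lambda_1\geq\lambda_2$ be the eigenvalues of $A^{-1/2}A_hA^{-1/2}$, and put
\[
\beta=\sqrt{\lambda_1}-\sqrt{\lambda_2},\qquad\eta=\sqrt{\lambda_1\lambda_2}=\sqrt{f_h/f}.
\]
Since $f$ is Lipschitz continuous, $|\eta-1|\leq Ch$. Also $|\sqrt{\lambda_i}-\sqrt\eta|\leq\beta$ for $i=1,2$. Therefore
\begin{equation}\label{eq:point}
|A_h-A|\leq C(\beta+\beta^2+h),\qquad\det(A_h-A)=f(\lambda_1-1)(\lambda_2-1)=f\big((1-\eta)^2-\beta^2\big).
\end{equation}
As $\nabla_h\vv=(A_h-A)+(A-\nabla\vxi)$, it follows that, for small $h$,
\[
\det\nabla_h\vv\leq-f_0\beta^2+Ch(\beta+\beta^2)+Ch^2\leq-\tfrac12f_0\beta^2+Ch^2 .
\]
Combining this with \eqref{eq:lower} gives $\|\beta\|_{L^2(\Omega_h)}\leq Ch$. The $L^1$ estimate now follows from \eqref{eq:point}.

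If the meshes are quasi-uniform, we integrate $|A_h|\leq C(1+\beta^2)$ over a triangle $K$ and get $|A_h|\leq C(1+h^2/|K|)\leq C$ on $K$. Then $\beta$ is bounded, so $|A_h-A|\leq C(\beta+h)$, and the $L^2$ estimate follows.
\end{proof}

\section{Conclusions}

We proposed a piecewise quadratic method for the planar Monge--Amp\`ere equation in which the gradient has one conforming and one nonconforming component. This choice gives one equation per unknown and an exact boundary formula for the total discrete mass. From these two facts we proved that the method is solvable on every admissible mesh and converges to the Aleksandrov solution for every nonnegative integrable density. We also proved convergence of the Hessians for nonsmooth solutions and the optimal rate for smooth ones.

Our results do not cover boundaries with flat parts or corners, merely continuous boundary data, or singular measures on the right-hand side, for which monotone schemes remain the available tool. The construction is two-dimensional, and already in the linear theory the Kouhia--Stenberg element has no direct analogue in three dimensions \cite{HS}. We have not carried out numerical experiments.

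\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{AF} D. N. Arnold and R. S. Falk, \emph{A uniformly accurate finite element method for the Reissner--Mindlin plate}, SIAM J. Numer. Anal., 26 (1989).

\bibitem{Aw} G. Awanou, \emph{Standard finite elements for the numerical resolution of the elliptic Monge--Amp\`ere equation: Aleksandrov solutions}, ESAIM Math. Model. Numer. Anal., 51 (2017).

\bibitem{BCM} J.-D. Benamou, F. Collino, and J.-M. Mirebeau, \emph{Monotone and consistent discretization of the Monge--Amp\`ere operator}, Math. Comp., 85 (2016).

\bibitem{BD} J.-D. Benamou and V. Duval, \emph{Minimal convex extensions and finite difference discretisation of the quadratic Monge--Kantorovich problem}, European J. Appl. Math., 30 (2019).

\bibitem{BFO} J.-D. Benamou, B. D. Froese, and A. M. Oberman, \emph{Two numerical methods for the elliptic Monge--Amp\`ere equation}, ESAIM Math. Model. Numer. Anal., 44 (2010).

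\bibitem{Bo} K. B\"ohmer, \emph{On finite element methods for fully nonlinear elliptic equations of second order}, SIAM J. Numer. Anal., 46 (2008).

\bibitem{BGNS} S. C. Brenner, T. Gudi, M. Neilan, and L.-Y. Sung, \emph{$C^0$ penalty methods for the fully nonlinear Monge--Amp\`ere equation}, Math. Comp., 80 (2011).

\bibitem{BSTZ} S. C. Brenner, L.-Y. Sung, Z. Tan, and H. Zhang, \emph{A convexity enforcing $C^0$ interior penalty method for the Monge--Amp\`ere equation on convex polygonal domains}, Numer. Math., 148 (2021).

\bibitem{DF} G. De Philippis and A. Figalli, \emph{$W^{2,1}$ regularity for solutions of the Monge--Amp\`ere equation}, Invent. Math., 192 (2013).

\bibitem{FGN} X. Feng, R. Glowinski, and M. Neilan, \emph{Recent developments in numerical methods for fully nonlinear second order partial differential equations}, SIAM Rev., 55 (2013).

\bibitem{FJ} X. Feng and M. Jensen, \emph{Convergent semi-Lagrangian methods for the Monge--Amp\`ere equation on unstructured grids}, SIAM J. Numer. Anal., 55 (2017).

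\bibitem{FN} X. Feng and M. Neilan, \emph{Mixed finite element methods for the fully nonlinear Monge--Amp\`ere equation based on the vanishing moment method}, SIAM J. Numer. Anal., 47 (2009).

\bibitem{Fi} A. Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.

\bibitem{GT1} D. Gallistl and N. T. Tran, \emph{Convergence of a regularized finite element discretization of the two-dimensional Monge--Amp\`ere equation}, Math. Comp., 92 (2023).

\bibitem{GT2} D. Gallistl and N. T. Tran, \emph{Stability and guaranteed error control of approximations to the Monge--Amp\`ere equation}, Numer. Math., 156 (2024).

\bibitem{Gr} P. Grisvard, \emph{Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.

\bibitem{Gu} C. E. Guti\'errez, \emph{The Monge--Amp\`ere Equation}, Birkh\"auser, 2001.

\bibitem{HS} J. Hu and M. Schedensack, \emph{Two low-order nonconforming finite element methods for the Stokes flow in 3D}, arXiv:1710.06682.

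\bibitem{KS} R. Kouhia and R. Stenberg, \emph{A linear nonconforming finite element method for nearly incompressible elasticity and Stokes flow}, Comput. Methods Appl. Mech. Engrg., 124 (1995).

\bibitem{KP} D. Y. Kwak and H. Park, \emph{Lowest-order virtual element methods for linear elasticity problems}, arXiv:2108.09971.

\bibitem{LR} M. Lindsey and Y. A. Rubinstein, \emph{Optimal transport via a Monge--Amp\`ere optimization problem}, SIAM J. Math. Anal., 49 (2017).

\bibitem{MW} T. S. Motzkin and W. Wasow, \emph{On the approximation of linear elliptic differential equations by difference equations with positive coefficients}, J. Math. Physics, 31 (1953).

\bibitem{NSZ} M. Neilan, A. J. Salgado, and W. Zhang, \emph{The Monge--Amp\`ere equation}, in Handbook of Numerical Analysis, vol. 21, Elsevier, 2020.

\bibitem{NW} M. Neilan and M. Wu, \emph{Discrete Miranda--Talenti estimates and applications to linear and nonlinear PDEs}, J. Comput. Appl. Math., 356 (2019).

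\bibitem{NNZ} R. H. Nochetto, D. Ntogkas, and W. Zhang, \emph{Two-scale method for the Monge--Amp\`ere equation: convergence to the viscosity solution}, Math. Comp., 88 (2019).

\bibitem{Ob} A. M. Oberman, \emph{Wide stencil finite difference schemes for the elliptic Monge--Amp\`ere equation and functions of the eigenvalues of the Hessian}, Discrete Contin. Dyn. Syst. Ser. B, 10 (2008).

\bibitem{OP} V. I. Oliker and L. D. Prussner, \emph{On the numerical solution of the equation $z_{xx}z_{yy}-z_{xy}^2=f$ and its discretizations, I}, Numer. Math., 54 (1988).

\bibitem{SS} I. Smears and E. S\"uli, \emph{Discontinuous Galerkin finite element approximation of Hamilton--Jacobi--Bellman equations with Cordes coefficients}, SIAM J. Numer. Anal., 52 (2014).

\end{thebibliography}

\end{document}
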